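\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}{Lemma}[section]
\newtheorem{CLA}{Claim}[section]
\theoremstyle{definition}
\newtheorem{DEF}{Definition}

\newcommand{\phibar}{\overline{\varphi}}
\newcommand{\psibar}{\overline{\psi}}

\begin{document}

\title{A short proof that a large chromatic index is determined\\ by the fractional chromatic index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a loopless multigraph with maximum degree $\Delta$, chromatic index $\chi'$ and fractional chromatic index $\chi_f'$. Chen, Gao, Kim, Postle and Shan showed that $\chi'=\lceil\chi_f'\rceil$ if $\chi'\ge\Delta+\sqrt[3]{\Delta/2}$, and also if $\chi'>\frac{23}{22}\Delta+\frac{20}{22}$. We give a short proof of both results. It uses only Kempe changes and counting, and does not assume Tashkinov's theorem. The argument works whenever $\chi'\ge\Delta+2$, so it is also a new proof of the Goldberg--Seymour conjecture, which was first settled by Chen, Jing and Zang.
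\end{abstract}

\section{Introduction}

All graphs are finite and loopless, and parallel edges are allowed. For a graph $G$ with maximum degree $\Delta$, the {\it chromatic index} $\chi'=\chi'(G)$ is the smallest number of matchings that partition $E(G)$. The {\it fractional chromatic index} $\chi_f'=\chi_f'(G)$ is the smallest total of nonnegative weights on the matchings of $G$ under which each edge is covered with weight $1$. Thus $\Delta\le\chi_f'\le\chi'$. A matching has at most $(|X|-1)/2$ edges inside a set $X$ of odd size, so
\begin{equation}\label{EQ:density}
\chi_f'\ge \frac{2|E(G[X])|}{|X|-1}\qquad\mbox{for every $X\subseteq V(G)$ with $|X|\ge3$ odd.}
\end{equation}

Gupta~\cite{Gupta}, Goldberg~\cite{Goldberg}, Andersen~\cite{Andersen} and Seymour~\cite{Seymour} conjectured that $\chi'\ge\Delta+2$ forces $\chi'=\lceil\chi_f'\rceil$. Kahn~\cite{Kahn} proved an asymptotic version. Building on the trees of Tashkinov~\cite{Tashkinov}, Scheide~\cite{Scheide} and Chen, Yu and Zang~\cite{CYZ} obtained the equality for $\chi'>\Delta+\sqrt{\Delta/2}$. The main theorem of Chen, Gao, Kim, Postle and Shan~\cite{CGKPS} replaces the square root by a cube root.

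\begin{THM}\label{THM:cubic}
If $\chi'\ge\Delta+\sqrt[3]{\Delta/2}$, then $\chi'=\lceil\chi_f'\rceil$.
\end{THM}

Their second theorem is the case $m=23$ of a conjecture of Jakobsen~\cite{Jakobsen}, in which the hypothesis is $\chi'>\frac{m}{m-1}\Delta+\frac{m-3}{m-1}$.

\begin{THM}\label{THM:23}
If $\chi'>\frac{23}{22}\Delta+\frac{20}{22}$, then $\chi'=\lceil\chi_f'\rceil$.
\end{THM}

The proofs in~\cite{CGKPS} start from Tashkinov's theorem and from Scheide's results on maximum Tashkinov trees, and continue with a case analysis of extended trees. Chen and Jing~\cite{CJ} improved $\Delta/2$ to $\Delta/4$ (for $\Delta\ge5$) and $23$ to $39$. The whole conjecture was proved by Chen, Jing and Zang~\cite{CJZ} in a paper of 91 pages. Algorithmic proofs were later presented by Jing~\cite{Jing} and by Chen, Hao, Yu and Zang~\cite{CHYZ}; these still require several kinds of tree extension and an analysis of how each behaves under recoloring.

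We derive Theorems~\ref{THM:cubic} and~\ref{THM:23} from the full statement, which we prove without quoting any result on edge-colorings.

\begin{THM}\label{THM:GS}
If $\chi'\ge\Delta+2$, then $\chi'=\lceil\chi_f'\rceil$.
\end{THM}

As in the earlier work, we leave one edge uncolored and grow around it a set in which no two vertices miss the same color. Two things make the proof short. First, we never follow an alternating path outside the set through a sequence of recolorings. We add a vertex when it is {\it rigid}, meaning that it shares no missing color with the set under any coloring that respects certain frozen edges. One lemma (Lemma~\ref{LEM:add}) then handles every way of adding a vertex. Second, a counting argument (Section~\ref{SEC:count}) shows that rigid vertices suffice to reach a dense set. It replaces the parallel and revisiting extensions of~\cite{CJZ} and the analysis of exits under Kempe changes in~\cite{Jing,CHYZ}. Unlike those two papers, we do not obtain a polynomial-time algorithm.

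Several ingredients are borrowed. The proof of Lemma~\ref{LEM:add} adapts the path argument of Kierstead~\cite{Kierstead} and the induction of Tashkinov~\cite{Tashkinov}. Reserving two colors for each troublesome color, and changing the reservation when growth stops, is due to Chen and Jing~\cite{CJ}. Our equivalent colorings are a form of the stable colorings of~\cite{CGKPS,CJ,CJZ}. Claim~\ref{CLA:firm} is the interchangeability property of~\cite{CJZ,Jing}, and we prove it by the shortening argument of~\cite[Lemma 3.1]{CHYZ}. Lemma~\ref{LEM:recorded} extends the argument behind the connecting edges of~\cite{CGKPS}; see also~\cite{SSTF}. Choosing a defective edge as late as possible, and either passing through it or recoloring it, comes from~\cite{CJZ}.

Section 2 fixes notation. Section 3 shows how to extend a set through a rigid vertex. Section 4 repeats this extension and proves the three theorems.

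\section{Preliminaries}

\subsection{Basic definitions and notation}

Until Section~\ref{SEC:end} we fix a graph $G$, an integer $k\ge\Delta(G)+1$, and an edge $e$ with ends $x$ and $y$, such that $G-e$ is $k$-edge-colorable and $G$ is not. A {\it coloring} always means a proper edge-coloring of $G-e$ with colors $1,\dots,k$.

For a coloring $\varphi$, let $\phibar(v)$ be the set of colors {\it missing} at $v$, that is, appearing on no edge incident with $v$. Let $\phibar(X)=\bigcup_{v\in X}\phibar(v)$. Every vertex misses at least one color. Each of $x$ and $y$ misses at least two, and $\phibar(x)\cap\phibar(y)=\emptyset$. We write $X+v$ for $X\cup\{v\}$. An edge of $G-e$ is {\it at} $X$ if it has an end in $X$. It is a {\it boundary edge} of $X$ if it also has an end outside $X$; we then speak of its {\it inner} and {\it outer} ends.

For distinct colors $\alpha,\beta$, an {\it $(\alpha,\beta)$-chain} is a component of the spanning subgraph whose edges are those colored $\alpha$ or $\beta$. It is a cycle or a path, possibly with a single vertex. In the latter case we call it an {\it $(\alpha,\beta)$-path}. The ends of these paths are exactly the vertices that miss $\alpha$ or $\beta$. To {\it swap} a chain is to interchange its two colors. This gives a coloring, and changes missing colors only at the ends of the chain.

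\subsection{Elementary sets and closed sets}

With respect to a coloring $\varphi$, a vertex set $X$ is {\it elementary} if no two of its vertices miss the same color. It is {\it $\alpha$-closed} if no boundary edge has color $\alpha$, and {\it closed} if it is $\alpha$-closed for every $\alpha\in\phibar(X)$. The {\it closure} of $X$ is the smallest closed set containing $X$. It is obtained by repeatedly adding the outer end of a boundary edge whose color is missing in the current set. A color is {\it defective} for $X$ if it appears on at least two boundary edges; these edges are also called defective.

If $X$ is $\alpha$-closed and $\beta$-closed, we may {\it exchange $\alpha$ and $\beta$ outside $X$}, that is, on all edges not at $X$. This changes nothing at $X$, and interchanges the roles of $\alpha$ and $\beta$ at every other vertex.

Let $N_\gamma(X,\varphi)$ be the set of vertices of $X$ that either miss $\gamma$ or are the inner end of a boundary edge colored $\gamma$.

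\begin{LEM}\label{LEM:parity}
Let $x,y\in X$.
\begin{itemize}
\item[$(1)$] $|N_\gamma(X,\varphi)|\equiv|X|\pmod 2$ for each $\gamma$, and $\sum_\gamma|N_\gamma(X,\varphi)|=k|X|-2(|E(G[X])|-1)$. In particular, this sum does not depend on $\varphi$.
\item[$(2)$] If $X$ is elementary and closed, then $|X|$ is odd, $|\phibar(X)|\ge|X|+2$, and $|N_\gamma(X,\varphi)|=1$ for every color $\gamma$ that is not defective.
\end{itemize}
\end{LEM}

\begin{proof}
The edges colored $\gamma$ inside $X$ form a perfect matching of $X-N_\gamma(X,\varphi)$, which gives (1). In (2), the bound on $|\phibar(X)|$ follows by adding up $|\phibar(v)|$. For $\gamma\in\phibar(X)$ we have $|N_\gamma(X,\varphi)|=1$, so $|X|$ is odd. For any other nondefective color, $|N_\gamma(X,\varphi)|$ is odd and at most $1$.
\end{proof}

\subsection{Exits}

An {\it $(\alpha,\delta)$-exit} of $X$ is a subpath of an $(\alpha,\delta)$-path that starts in $X$, has no other vertex in $X$, and ends at a vertex outside $X$ missing $\alpha$ or $\delta$. If $X$ is $\alpha$-closed, then each such exit starts with an edge colored $\delta$, and different $(\alpha,\delta)$-exits are vertex-disjoint.

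A color $\alpha\in\phibar(X)$ is {\it firm} for $X$ if $X$ is $\alpha$-closed and has at most one $(\alpha,\delta)$-exit for each $\delta\ne\alpha$. In that case every $(\alpha,\delta)$-path with both ends outside $X$ is disjoint from $X$, since otherwise it would contain two exits.

\section{An extension of elementary sets}

\subsection{Definitions and basic properties}

\begin{DEF}
A {\it frame} $(X,F,\varphi)$ consists of a vertex set $X$ containing $x$, a set $F$ of edges at $X$, called {\it frozen}, and a coloring $\varphi$. A coloring $\psi$ {\it fits} the frame if it agrees with $\varphi$ on $F$ and $\psibar(v)=\phibar(v)$ for all $v\in X$. The colors in $\varphi(F)-\phibar(X)$ are {\it pending}.
\begin{itemize}
\item The frame is {\it sealed} if $X$ is elementary and, under every fitting coloring and for all distinct $\alpha,\beta\in\phibar(X)$, each $(\alpha,\beta)$-path that meets $X$ has both ends in $X$.
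\item A color $\sigma\in\phibar(X)$ is a {\it hub} if, under every fitting coloring and for every $\beta\ne\sigma$, no $(\sigma,\beta)$-path with both ends outside $X$ contains a frozen edge.
\item A vertex $w\notin X$ is {\it rigid} if it misses no color of $\phibar(X)$ under any fitting coloring.
\end{itemize}
\end{DEF}

These notions are unchanged if $\varphi$ is replaced by a fitting coloring. Enlarging $X$ keeps every hub and creates no pending color. A color that is firm for $X$ under every fitting coloring is a hub.

\begin{LEM}\label{LEM:freeze}
Let $(X,F,\varphi)$ be sealed, let $\Gamma$ be a set of hubs, and let $F'$ be a set of edges at $X$ with colors in $\phibar(X)-\Gamma$. Then $(X,F\cup F',\varphi)$ is sealed and has the same pending colors. In this frame all colors of $\Gamma$ are hubs, and the outer end of each boundary edge in $F'$ is rigid.
\end{LEM}

\begin{proof}
The first assertion is immediate. Consider a coloring that fits the new frame, and an edge $f\in F'$ with color $\theta$. If $\sigma\in\Gamma$ and a $(\sigma,\beta)$-path contains $f$, then $\beta=\theta\in\phibar(X)$, so the path has both ends in $X$. Hence $\sigma$ is still a hub. If $f$ has an outer end that misses some $\alpha\in\phibar(X)$, then the $(\alpha,\theta)$-path ending there meets $X$, which is impossible in a sealed frame.
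\end{proof}

\begin{LEM}\label{LEM:add}
Let $(X,F,\varphi)$ be a sealed frame with set $D$ of pending colors and with at least $2|D|+2$ hubs. If $u_0$ is rigid, then $(X+u_0,F,\varphi)$ is sealed.
\end{LEM}

\begin{proof}
Fix a set $\Gamma$ of $2|D|+2$ hubs and put $Y=X+u_0$. In this proof, ``fitting'' refers to $(X,F,\varphi)$. The set $Y$ is elementary under every fitting coloring.

A {\it bad tail} of length $p\ge1$ consists of
\begin{itemize}
\item a fitting coloring $\psi$;
\item a path $(v,e_1,u_1,\dots,e_p,u_p)$ in $G-e$ with $v\in Y$ and $u_1,\dots,u_p\notin Y$;
\item disjoint sets $\Gamma_1,\dots,\Gamma_{p-1}\subseteq\Gamma$, where $|\Gamma_i|=2$ if $u_i$ misses a color of $D$, and $\Gamma_i=\emptyset$ otherwise.
\end{itemize}
With the notation $W=Y\cup\{u_1,\dots,u_{p-1}\}$ and
\[
O_0=\psibar(Y)-(\Gamma_1\cup\dots\cup\Gamma_{p-1}),\qquad O_i=\psibar(u_i)\cup\Gamma_i\quad(1\le i<p),
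\]
we require that
\begin{itemize}
\item[(a)] $\psi(e_i)\in O_0\cup\dots\cup O_{i-1}$ for $1\le i\le p$, and
\item[(b)] $W$ is elementary and $u_p$ misses a color of $\psibar(W)$.
\end{itemize}
Condition (a) is inherited by initial segments of the path.

Suppose that the lemma fails. Then for some fitting $\psi$ and some $\alpha,\beta\in\psibar(Y)$, an $(\alpha,\beta)$-path meets $Y$ and has an end outside $Y$. Follow it toward that end from its last vertex in $Y$, and stop as soon as $Y$ together with the visited vertices is not elementary. At most $|D|$ of the intermediate vertices miss a color of $D$, so the sets $\Gamma_i$ can be chosen in $\Gamma-\{\alpha,\beta\}$. Thus a bad tail exists.

Take a bad tail with $p$ minimum and write $z=u_p$. The sets $O_0,\dots,O_{p-1}$ partition $\psibar(W)$, so by (a) no color of $O_i$ appears on $e_1,\dots,e_i$. At most $|D|$ of the sets $\Gamma_i$ are nonempty, so we can fix a set $\Gamma_0\subseteq\Gamma\cap O_0$ of two colors. For every $i$ with $\Gamma_i=\emptyset$, the colors missing at $u_i$ lie outside $\phibar(X)\cup D$, and therefore do not appear on $F$.

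\begin{CLA}\label{CLA:convert}
Let $0\le i<p$, and let $\alpha,\beta\in O_0\cup\dots\cup O_i$ be distinct colors that do not appear on $e_1,\dots,e_i$. Assume that one of them is in $\Gamma$ or that neither appears on $F$. If $z$ misses $\alpha$, then swapping the $(\alpha,\beta)$-path at $z$ gives a bad tail, with the same path and the same sets $O_j$, in which $z$ misses $\beta$.
\end{CLA}

\noindent{\it Proof of the claim.} By assumption, swapping an $(\alpha,\beta)$-path with both ends outside $X$ gives a fitting coloring and leaves $e_1,\dots,e_i$ unchanged.

We first show that the vertices of $W$ missing $\alpha$ and $\beta$ are the ends of one $(\alpha,\beta)$-path. This is clear if they coincide, and it holds if both are in $X$ because the frame is sealed. Otherwise one of them is $u_h$ with $0\le h\le i$, and the other lies in $X\cup\{u_0,\dots,u_{h-1}\}$. If the path at $u_h$ does not end at the other, then its second end is outside $W$. After swapping it, $u_h$ shares a missing color with $X\cup\{u_0,\dots,u_{h-1}\}$. For $h=0$ this contradicts rigidity, and for $h\ge1$ it gives a bad tail of length $h<p$.

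Hence the path at $z$ has both ends outside $W$, and swapping it changes no missing color in $W$. Condition (a) survives because both colors are allowed on $e_{i+1},\dots,e_p$. This proves the claim.

\medskip
We call this operation {\it converting $\alpha$ to $\beta$}. Among bad tails of length $p$, choose one and an index $i$, as large as possible, such that $z$ misses a color of $O_i$. In each of two cases we either reach a contradiction or arrange that
\begin{itemize}
\item[$(*)$] $i<p-1$, and $z$ misses a color $\alpha\in O_i$ that is not the color of $e_{i+1}$ and that either lies in $\Gamma$ or does not appear on $F$.
\end{itemize}
This suffices. Given $(*)$, take $\beta\in\Gamma_{i+1}$ if that set is nonempty, and $\beta\in\psibar(u_{i+1})$ otherwise. Claim~\ref{CLA:convert}, applied with $i+1$, converts $\alpha$ to $\beta\in O_{i+1}$, contrary to the choice of $i$.

{\flushleft\bf Case 1:} $e_{i+1}$ is incident with $u_i$. This always holds if $i\ge1$.

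We may assume that $z$ misses a color $\beta\in\psibar(u_i)$. If $\Gamma_i=\emptyset$, this is already so. Otherwise it takes at most two conversions, passing through a color of $\Gamma_i$.

If $i=p-1$, recolor $e_p$ with $\beta$. Since $e_p$ is not at $X$, the new coloring fits. Now $u_i$ misses the former color of $e_p$, which by (a) is missing at another vertex of $W$. This contradicts rigidity if $p=1$, and gives a shorter bad tail if $p\ge2$.

So $i<p-1$. If $\Gamma_i=\emptyset$, then $(*)$ holds with $\alpha=\beta$. Otherwise convert $\beta$ to a color $\alpha\in\Gamma_i$ different from $\psi(e_{i+1})$. This does not affect $e_{i+1}$, so $(*)$ holds.

{\flushleft\bf Case 2:} $i=0$ and $v\in X$.

Write $\Gamma_0=\{\sigma,\sigma'\}$. After at most one conversion, $z$ misses $\sigma$. Let $\theta$ be the color of $e_1$ at this point.

Suppose that $p\ge2$. If $\theta\ne\sigma$, then $(*)$ holds. If $\theta=\sigma$, convert $\sigma$ to $\sigma'$. The swapped path avoids $X$ because the frame is sealed, so $e_1$ keeps its color and $(*)$ holds.

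Suppose that $p=1$. The $(\sigma,\theta)$-path at $z$ contains $e_1$ and so meets $X$. Hence $\theta\notin\phibar(X)$, and in particular $\theta\ne\sigma'$. Convert $\sigma$ to $\theta$, and then $\theta$ to $\sigma'$. Now $e_1$ has color $\sigma$ and $z$ misses $\sigma'$. The $(\sigma,\sigma')$-path at $z$ meets $X$, although the frame is sealed. This contradiction completes the proof.
\end{proof}

\subsection{The extension theorem}

\begin{THM}\label{THM:closure}
Let $(B,F,\varphi)$ be a sealed frame with set $D$ of pending colors, let $\Gamma$ be a set of at least $2|D|+2$ hubs, and let $w$ be rigid. Assume that
\begin{itemize}
\item[{\rm(i)}] $B=\{x\}$ and $w=y$, or
\item[{\rm(ii)}] some color of $\phibar(B)-\Gamma$ is firm for $B$ under every fitting coloring.
\end{itemize}
Then, under $\varphi$, the closure of $B+w$ is elementary and all its missing colors are firm for it.
\end{THM}

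\begin{proof}
We use induction on $|V(G)-B|$. For a fitting coloring $\psi$, start with $B+w$ and, as long as possible, add the outer end of a boundary edge whose color is missing in the current set and is not in $\Gamma$. The resulting set $Z(\psi)$ does not depend on the choices made. We order its vertices as they were added, with $B$ first.

Apply Lemma~\ref{LEM:add} to $w$, and then Lemmas~\ref{LEM:freeze} and~\ref{LEM:add} to each later vertex, freezing the edge used to add it. This gives a sealed frame on $Z(\psi)$ in which the colors of $\Gamma$ are hubs and all pending colors lie in $D$. In particular, $Z(\psi)$ is elementary under $\psi$.

\begin{CLA}\label{CLA:firm}
If $\psi$ fits $(B,F,\varphi)$, then every $\alpha\in\psibar(Z(\psi))-\Gamma$ is firm for $Z(\psi)$ under $\psi$.
\end{CLA}

\noindent{\it Proof of the claim.} The set $Z=Z(\psi)$ is $\alpha$-closed by construction. Suppose that it has two $(\alpha,\delta)$-exits $P$ and $P'$, and choose $\psi,\alpha,\delta,P,P'$ so that their total length is minimum. Since the frame on $Z$ is sealed, $\delta\notin\psibar(Z)$; in particular $\delta\notin\Gamma$. Let $P$ run from $v$ to $z$ and $P'$ from $v'$ to $z'$, where $v'$ precedes $v$.

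If $v\in B$, then $|B|\ge2$, so (ii) supplies a firm color $\alpha'\notin\Gamma$. Exchange $\alpha$ and $\alpha'$ outside $Z$. The new coloring fits, and $P,P'$ are two $(\alpha',\delta)$-exits of $B$, a contradiction.

So $v\notin B$. Take $\beta\in\psibar(v)$; then $\beta\notin\Gamma$ as $Z$ is elementary. Exchange $\alpha$ and $\beta$ outside $Z$. Now $P$ is an entire $(\beta,\delta)$-path. Swap it, and call the result $\psi'$. Among the edges at $Z$ only the first edge of $P$ has changed, and it is not at $B$. So $\psi'$ fits, and $Z'=Z(\psi')$ contains all vertices of $Z$ up to and including $v$. Since $v$ now misses $\delta$, the set $Z'$ is $\delta$-closed and contains the second vertex of $P'$.

Under $\psi'$, both $P$ and $P'$ use only $\beta$ and $\delta$, and each of $z,z'$ misses one of these colors. Suppose that $z$ or $z'$ lies in $Z'$. As $Z'$ is elementary, that vertex misses $\beta$. Then $Z'$ is also $\beta$-closed, so it contains $P$ and $P'$. But now three vertices $v,z,z'$ of the elementary set $Z'$ each miss $\beta$ or $\delta$, which is impossible. Hence $z,z'\notin Z'$, and $P,P'$ contain two $(\delta,\beta)$-exits of $Z'$ with smaller total length. This contradiction proves the claim.

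\medskip
Now let $Z=Z(\varphi)$. Let $F'$ consist of $F$ and all edges at $Z$ with colors in $\phibar(Z)-\Gamma$. By Lemma~\ref{LEM:freeze}, $(Z,F',\varphi)$ is sealed, its pending colors lie in $D$, and the colors of $\Gamma$ are hubs. Any $\psi$ that fits this frame also fits $(B,F,\varphi)$, and it has $Z(\psi)=Z$ because it gives each color of $\phibar(Z)-\Gamma$ to the same edges at $Z$ as $\varphi$ does. By the claim, the colors of $\phibar(Z)-\Gamma$ are firm for $Z$ under every such $\psi$. Therefore {\it all} colors of $\phibar(Z)$ are hubs of $(Z,F',\varphi)$. Fix $\alpha\in\phibar(w)$, and note that $\alpha\notin\Gamma$.

If $Z$ is closed under $\varphi$, it is the closure of $B+w$. For any $\gamma\in\phibar(Z)$, exchanging $\alpha$ and $\gamma$ outside $Z$ gives a fitting coloring, under which $\alpha$ is firm. Hence $\gamma$ is firm under $\varphi$, as required.

Otherwise some boundary edge $f$ of $Z$ has a color $\gamma\in\Gamma$. Under either (i) or (ii) we have $|\phibar(Z)|\ge|\phibar(B)|+|\phibar(w)|\ge|\Gamma|+2$. Choose $\Gamma'\subseteq\phibar(Z)-\{\alpha,\gamma\}$ with $|\Gamma'|=|\Gamma|$. By Lemma~\ref{LEM:freeze}, the frame $(Z,F'\cup\{f\},\varphi)$, the set $\Gamma'$ and the outer end $w'$ of $f$ satisfy the hypotheses of the theorem, with $\alpha$ as the color in (ii). The sets $Z+w'$ and $B+w$ have the same closure, so induction finishes the proof.
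\end{proof}

\section{Proofs of Theorems~\ref{THM:cubic}, \ref{THM:23} and~\ref{THM:GS}}

\subsection{Towers}

Let $X$ be a vertex set and $K$ a set of colors. Two colorings are {\it $(X,K)$-equivalent} if they have the same missing colors at each vertex of $X$, and give each color of $K$ to the same edges at $X$. The colorings $(X,K)$-equivalent to $\varphi$ are precisely those that fit $(X,F,\varphi)$, where $F$ is the set of edges at $X$ with colors in $K$.

\begin{DEF}
A {\it tower} consists of a coloring $\varphi$, distinct vertices $v_1=x,v_2=y,v_3,\dots,v_n$ with $n\ge2$, and color sets $K_2\subseteq\dots\subseteq K_n$, where $K_2=\{\alpha_0\}$ for some $\alpha_0\in\phibar(x)$. Write $X_i=\{v_1,\dots,v_i\}$. For $2\le i<n$, the step from $i$ to $i+1$ must be of one of two types.
\begin{itemize}
\item[{\bf(T)}] An edge joining $X_i$ to $v_{i+1}$ has a color $\theta\in\phibar(X_i)$, and $K_{i+1}=K_i\cup\{\theta\}$. If $i$ is even, then $\theta\in K_i$.
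\item[{\bf(R)}] The index $i$ is odd, and $X_i$ is closed under every coloring $(X_i,K_i)$-equivalent to $\varphi$. We have $K_{i+1}=K_i\cup\{\gamma,\delta\}$ for some $\gamma\in\phibar(X_i)$ and some color $\delta$, either of which may already be in $K_i$. The vertex $v_{i+1}$ misses no color of $\phibar(X_i)$ under any coloring $(X_i,K_{i+1})$-equivalent to $\varphi$.
\end{itemize}
\end{DEF}

Initial segments of a tower are towers. A tower remains a tower when $\varphi$ is replaced by an $(X_{n-1},K_n)$-equivalent coloring. The color set grows only at odd indices, each time by at most two colors, of which at most one is not missing in the current set. Hence, for odd $i\ge3$,
\begin{equation}\label{EQ:budget}
|K_i|\le i-2,\qquad\mbox{and}\qquad |K_{i+1}-\phibar(X_i)|\le\frac{i-1}{2}\quad\mbox{if $i<n$.}
\end{equation}

\begin{LEM}\label{LEM:tower}
In every tower, $X_n$ is elementary. If $X_n$ is closed, then all its missing colors are firm for it.
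\end{LEM}

\begin{proof}
We use induction on $n$. If all steps are of type (T), then $X_n$ lies in the closure of $\{x,y\}$, and equals it if $X_n$ is closed. Apply Theorem~\ref{THM:closure}(i) to the sealed frame $(\{x\},\emptyset,\varphi)$ with $\Gamma=\phibar(x)$.

Otherwise let the last step of type (R) go from $i$ to $i+1$. Then $X_n$ lies in the closure of $X_i+v_{i+1}$, and equals it if $X_n$ is closed. Consider the frame on $X_i$ whose frozen edges are the edges at $X_i$ with colors in $K_{i+1}$. Under every fitting coloring, $X_i$ is closed and is the vertex set of a tower. By induction it is elementary and all its missing colors are firm. So the frame is sealed and all these colors are hubs. The vertex $v_{i+1}$ is rigid by (R). If $D$ is the set of pending colors, then Lemma~\ref{LEM:parity} and~(\ref{EQ:budget}) give $|\phibar(X_i)|\ge i+2\ge2|D|+3$. Apply Theorem~\ref{THM:closure}(ii), with $\Gamma$ consisting of all colors of $\phibar(X_i)$ but one.
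\end{proof}

A tower is {\it maximal} if no further step can be appended, even after replacing $\varphi$ by an $(X_n,K_n)$-equivalent coloring. Every tower extends to a maximal one whose coloring is $(X_n,K_n)$-equivalent to $\varphi$.

\begin{LEM}\label{LEM:maximal}
In a maximal tower, $n$ is odd and $X_n$ is closed under every coloring $(X_n,K_n)$-equivalent to $\varphi$. Moreover, for any $w\notin X_n$, any $\beta,\gamma\in\phibar(X_n)$ and any color $\delta$, there is a coloring $(X_n,K_n\cup\{\gamma,\delta\})$-equivalent to $\varphi$ under which $w$ misses $\beta$.
\end{LEM}

\begin{proof}
Only $x$ misses $\alpha_0$ in $X_n$. If $n$ were even, some boundary edge would have color $\alpha_0$, allowing a step of type (T). So $n$ is odd, and closedness follows because no step of type (T) is possible. Since $w$ cannot be added by a step of type (R), it misses some $\beta'\in\phibar(X_n)$ under a coloring $(X_n,K_n\cup\{\gamma,\delta\})$-equivalent to $\varphi$. Exchange $\beta$ and $\beta'$ outside $X_n$.
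\end{proof}

\begin{LEM}\label{LEM:recorded}
In a maximal tower, let $\delta$ be defective for $X_n$. If the inner ends of all boundary edges colored $\delta$ lie in $X_j$, then $\delta\in K_j$.
\end{LEM}

\begin{proof}
Note that $j\ge2$ and $\delta\notin\phibar(X_n)$. Suppose that $\delta\notin K_j$, and let $i\ge j$ be the largest index with $\delta\notin K_i$. Either $i=n$, or the step from $i$ to $i+1$ is of type (R). In both cases $i$ is odd and $X_i$ is closed under every coloring $(X_i,K_i)$-equivalent to $\varphi$. By Lemma~\ref{LEM:parity} and~(\ref{EQ:budget}), some vertex $u\in X_i$ misses a color $\gamma\notin K_i$.

No other vertex of $X_n$ misses $\gamma$ or $\delta$, so the $(\gamma,\delta)$-path at $u$ leaves $X_n$. Let $w$ be its first vertex outside $X_n$. By Lemma~\ref{LEM:maximal}, $w$ misses $\gamma$ under some $\psi$ that is $(X_n,K_n\cup\{\gamma,\delta\})$-equivalent to $\varphi$. Under $\psi$, the $(\gamma,\delta)$-path at $u$ has the same initial segment but stops at $w$. It therefore contains only one boundary edge of $X_n$.

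Another boundary edge $f$ of color $\delta$ then lies on a $(\gamma,\delta)$-chain with no end in $X_n$. Swap this chain. Since $\gamma,\delta\notin K_i$, the result is $(X_i,K_i)$-equivalent to $\varphi$. But $f$ is a boundary edge of $X_i$ and now has color $\gamma$, so $X_i$ is not closed, a contradiction.
\end{proof}

\subsection{The major result}\label{SEC:count}

\begin{THM}\label{THM:dense}
There are a coloring and a set containing $x$ and $y$ that is elementary, closed, and has no defective color.
\end{THM}

\begin{proof}
The vertex set of a maximal tower is elementary and closed, by Lemmas~\ref{LEM:tower} and~\ref{LEM:maximal}. Suppose that each such set has a defective color. Among all maximal towers and all their defective boundary edges, choose a tower and an edge $f$ for which the index $j$ of the inner end $v_j$ is largest. We use the notation of the definition for this tower.

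Let $\delta=\varphi(f)$, and let $w$ be the outer end of $f$. Let $f'$ be another boundary edge of color $\delta$, with outer end $w'$. The inner end of $f'$ lies in $X_{j-1}$, and $\delta\in K_j$ by Lemma~\ref{LEM:recorded}. Fix $\beta\in\phibar(v_j)$. Lemma~\ref{LEM:maximal} gives two colorings $\psi$ and $\pi$, both $(X_n,K_n)$-equivalent to $\varphi$, such that
\[
\mbox{$w$ misses $\beta$ under $\psi$,}\qquad\mbox{$w'$ misses $\alpha_0$ under $\pi$.}
\]
We use $\psi$ to build a set containing $w'$, and then show that this set has too many edges for $\pi$ to exist.

Obtain $\psi_1$ from $\psi$ by recoloring $f$ with $\beta$. This coloring is $(X_{j-1},K_j)$-equivalent to $\varphi$, so $v_1,\dots,v_j$ and $K_2,\dots,K_j$ form a tower under $\psi_1$. Now $v_j$ misses $\delta\in K_j$, so we can add $w'$ through $f'$ by a step of type (T). Extend the result to a maximal tower, with vertex set $U$ and coloring $\psi_2$. Then $\psi_2$ is $(X_j,K_j)$-equivalent to $\psi_1$. By the choice of $j$, all defective boundary edges of $U$ under $\psi_2$ have their inner ends in $X_j$. By Lemma~\ref{LEM:recorded}, their colors lie in $K_j$.

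We claim that
\begin{equation}\label{EQ:compare}
|N_\gamma(U,\pi)|\ge|N_\gamma(U,\psi_2)|\qquad\mbox{for every color $\gamma$.}
\end{equation}
If $\gamma$ is not defective for $U$ under $\psi_2$, then by Lemma~\ref{LEM:parity} the right side is $1$ and the left side is odd. Suppose that $\gamma$ is defective. Each $u\in N_\gamma(U,\psi_2)$ is then the inner end of a boundary edge $g$ of $U$ with $\psi_2(g)=\gamma$. Since $u\in X_j$ and $\gamma\in K_j$, we have $\psi_1(g)=\gamma$. If $g\ne f$, then $\pi(g)=\psi(g)=\gamma$. If $g=f$, then $u=v_j$ and $\gamma=\beta$, so $u$ misses $\gamma$ under $\pi$. Either way $u\in N_\gamma(U,\pi)$, which proves~(\ref{EQ:compare}).

For $\gamma=\alpha_0$ the inequality is strict, because $N_{\alpha_0}(U,\psi_2)=\{x\}$ while $N_{\alpha_0}(U,\pi)$ contains both $x$ and $w'$. But by Lemma~\ref{LEM:parity}(1), the two sides of~(\ref{EQ:compare}) have the same sum over all colors. This is a contradiction.
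\end{proof}

\subsection{Proofs of the three theorems}\label{SEC:end}

\begin{proof}[Proof of Theorem~\ref{THM:GS}]
Let $k=\chi'(G)-1\ge\Delta+1$. Take a minimal subgraph $H$ of $G$ that is not $k$-edge-colorable, and any edge $e$ of $H$. Apply Theorem~\ref{THM:dense} to $H$, $k$ and $e$, and let $X$ be the resulting set. By Lemma~\ref{LEM:parity}, $|X|\ge3$ is odd and $k=k|X|-2(|E(H[X])|-1)$. Thus $2|E(G[X])|>k(|X|-1)$. By~(\ref{EQ:density}), $k<\chi_f'\le\chi'=k+1$, and so $\chi'=\lceil\chi_f'\rceil$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{THM:cubic} and~\ref{THM:23}]
If $\Delta\ge3$, then $\sqrt[3]{\Delta/2}>1$ and $\frac{23}{22}\Delta+\frac{20}{22}>\Delta+1$. Either hypothesis therefore gives $\chi'\ge\Delta+2$, and Theorem~\ref{THM:GS} applies. If $\Delta\le2$, the components of $G$ are paths and cycles. When there is no odd cycle, $\chi'=\chi_f'=\Delta$. Otherwise $\chi'=3$, and $\chi_f'>2$ by~(\ref{EQ:density}). In both cases $\chi'=\lceil\chi_f'\rceil$.
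\end{proof}

\end{document}
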